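\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\X}{\mathcal X}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\eps}{\varepsilon}
\newenvironment{pf}{\noindent\underline{\bf Proof:}\ }{\ $\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent\underline{Step $(#1)$:}\ }

\begin{document}

\title{Chern Numbers and $K$-equivalence for Deligne--Mumford Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Chern numbers of three-dimensional orbifolds which are invariant under $K$-equivalence. For smooth varieties, a theorem of Totaro says that all such numbers come from the elliptic genus. For orbifolds one must add new invariants, which we construct from modular symbols. In prime index $p$, the number of invariants missed by the elliptic genus is the number of weight two newforms $f$ on $\Gamma_1(p)$ with $L(f,1)=0$. Thus Totaro's theorem holds for orbifold threefolds of index $p$ if and only if $p$ divides the order of the Monster. For the other primes it fails in every dimension at least three.

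\medskip
\noindent{\bf Key words:} Deligne--Mumford stacks, Chern numbers, elliptic genus, modular symbols.
\end{abstract}

\tableofcontents

\section{Introduction}

The Riemann--Roch formula of Kawasaki and To\"en \cite{ka,toe} computes Euler characteristics on a Deligne--Mumford stack by integrating over the inertia stack. A stack therefore has many more characteristic numbers than a variety, since every fixed locus contributes its own. On the other hand, a singular space often has many crepant smooth models which are stacks, with quite different fixed loci. One would like to know which characteristic numbers are independent of the model. The first example is the physicists' Euler characteristic, with which To\"en's list of examples ends. Its invariance is the numerical McKay correspondence \cite{ba}.

For smooth projective varieties the answer is known. A Chern number is invariant under flops, or equivalently under $K$-equivalence, if and only if it is a linear function of the complex elliptic genus (Totaro \cite[4.1]{tot}, Wang \cite{wan}, Borisov--Libgober \cite{bl1}). Borisov and Libgober extended this genus to log terminal pairs, hence to orbifolds, and proved the McKay correspondence for it \cite{bl1,bl2}. It is natural to expect that it is again the universal invariant. The corresponding question for group actions was raised by Waelder \cite{wae}.

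We show that the answer depends on the central values of $L$-functions. Let $p$ be a prime, and consider the three-dimensional orbifolds for which $pK$ descends to the moduli space. Then (\ref{tB})
$$\dim\frac{\{\mbox{Chern numbers invariant under $K$-equivalence}\}}{\{\mbox{those which are linear functions of the elliptic genus}\}}$$
is equal to the number of newforms $f\in S_2(\Gamma_1(p))$ with $L(f,1)=0$. So Totaro's theorem holds for these orbifolds exactly when
$$p\in\{2,3,5,7,11,13,17,19,23,29,31,41,47,59,71\}.$$
These are the primes dividing the order of the Monster.

\medskip
Three sections and an appendix follow. Section 2 fixes the notation for orbifolds, the elliptic genus and modular symbols.

Section 3 constructs the missing invariants. To each odd modular symbol $B$ we attach a crepant birational invariant $D_B$ of log terminal pairs of any dimension $n\geq3$. Batyrev's stringy Euler number is an integral, on a resolution, of the volumes of certain rational simplices. We replace the volume by a Dehn invariant, in which angles are measured by $B$. Modular symbols were brought into birational geometry by Kontsevich, Pestun and Tschinkel \cite{kpt}, who also describe them by scissors relations on cones; see \cite{kt} for orbifolds. We borrow that idea. Their invariants concern equivariant or representable birational maps, whereas a $K$-equivalence need not be representable.

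Section 4 proves that in dimension three nothing else occurs (\ref{tA}). For arbitrary stabilizers, every invariant Chern number has the form
$$\ell\circ\Ell+\sum_m D_{B_m}.$$
We then decide which $D_B$ are functions of the elliptic genus. The $L$-values enter through the theorem of Borisov and Gunnells on products of Eisenstein series \cite{bg}. In dimension $n\geq4$ we prove that new invariants exist, but we do not classify all invariants.

The appendix solves a linear problem on lattice polygons, on which the classification rests.

\section{Conventions and Notation}

We work over $\C$, and all cohomology has complex coefficients. The number of divisors of $m$ is $\sigma_0(m)$.

\subsection{Orbifolds and their Chern Numbers}

An \emph{orbifold} $\X$ is a connected, smooth and proper Deligne--Mumford stack with trivial generic stabilizer and projective moduli space $X$. We write $G_x$ for the stabilizer of a point and $T_x$ for its tangent representation. Let $\Delta=\sum(1-1/r_D)D$, where $r_D$ is the order of the generic stabilizer along the prime divisor $D$. Then $(X,\Delta)$ is a Kawamata log terminal (klt) pair. Two pairs, or two orbifolds, are \emph{$K$-equivalent} if they have a common resolution on which the pull-backs of the divisors $K+\Delta$ are equal.

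The \emph{index} of $\X$ is the order of the subgroup of $\C^*$ generated by the images of the characters $\det T_x:G_x\to\C^*$. We call $\X$ \emph{cyclotomic} if these characters are all injective. We then use them to identify each $G_x$ with a group of roots of unity.

Let $V$ be a faithful $n$-dimensional representation of a finite group $G$. Let $\X^{G,V}$ be the stack of points $x$ equipped with a homomorphism $G\to G_x$ for which $T_x\simeq V$. It is smooth and proper. On it $T_\X$ splits as $\bigoplus\rho\otimes T_\rho$, where $\rho$ runs over the irreducible representations of $G$.

\begin{df}
A \emph{Chern number} of $n$-dimensional orbifolds is a function
$$\phi(\X)=\sum_{(G,V)}\int_{\X^{G,V}}P_{G,V},$$
where each $P_{G,V}$ is a polynomial in the Chern classes of the $T_\rho$ which does not depend on $\X$. It is \emph{invariant} if it takes the same value on $K$-equivalent orbifolds.
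\end{df}

The sum is finite for each $\X$. The same definitions apply to a subclass, such as the orbifolds of index dividing $p$. By Riemann--Roch, the Euler characteristics of the tensor bundles of $\X$ are Chern numbers.

Suppose that $\X$ is cyclotomic. Let $\X_m$ be the smooth closed substack where $\mu_m\subset G_x$. The \emph{type} of a component of $\X_m$ is the unordered list $a=(a_1,\dots,a_n)$ of the characters of $\mu_m$ on $T_x$. It satisfies
$$a_1+\dots+a_n=1\quad\mbox{in }\Z/m.$$
On cyclotomic orbifolds a Chern number is thus a sum $\sum_m\phi_m$. The term $\phi_m$, said to be \emph{of level $m$}, has the form $m\int_{\X_m}P$, where the polynomial $P$ depends on the type.

\subsection{The Elliptic Genus}

Let $\theta$ be the odd Jacobi theta function of the lattice $\Z+\tau\Z$, and let $\wp$ be its Weierstrass function. Put $E=\theta'/\theta$ and $G=(E^2-\wp)/2$. There is a function $\eta$ of $\tau$ such that $E(x)=x^{-1}+\eta x+O(x^3)$ and $E'=\eta-\wp$. Kronecker's function (see \cite{za}) is
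$$F(x,z)=\frac{\theta'(0)\,\theta(x+z)}{\theta(x)\,\theta(z)}=\frac1z+E(x)+zG(x)+O(z^2).$$
It is symmetric in $x$ and $z$. For $\alpha,\beta\in\Q/\Z$ put $F_{\alpha,\beta}(x,z)=e^{2\pi i\beta z}F(x+\alpha+\beta\tau,z)$. The transformation laws of $\theta$ give
\begin{gather}
F_{\alpha,\beta}(x,z+1)=e^{2\pi i\beta}F_{\alpha,\beta}(x,z),\quad
F_{\alpha,\beta}(x,z+\tau)=e^{-2\pi i(x+\alpha)}F_{\alpha,\beta}(x,z),\label{per}\\
F_{\alpha,\beta}(x/j,z/j;\gamma\tau)=j\,e^{2\pi icxz/j}\,F_{\alpha',\beta'}(x,z;\tau).\label{mod}
\end{gather}
Here $\gamma\in SL_2(\Z)$ has second row $(c,d)$, $j=c\tau+d$, and $\alpha'+\beta'\tau=j(\alpha+\beta\gamma\tau)$.

Let $Z$ be a log resolution of a projective klt pair $(X,\Delta)$. Write the pull-back of $K_X+\Delta$ as $K_Z+\Delta_Z$, with $\Delta_Z=\sum(1-A_j)D_j$ and $A_j>0$. If the $x_i$ are the Chern roots of $Z$, the elliptic genus is
$$\Ell(X,\Delta)=\int_Z e^{-k(K_Z+\Delta_Z)}\prod_i x_iF(x_i,z)\prod_j\frac{F(D_j,A_jz)}{F(D_j,z)}.$$
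It is a function of $(z,k,\tau)$. It depends only on the $K$-equivalence class, because the direct image of the elliptic class is independent of $Z$ \cite[3.7]{bl2}. The parameter $k$ is included so that, on smooth varieties, we get the full complex elliptic genus used by Totaro. We put $\Ell(\X)=\Ell(X,\Delta)$.

A numerical function of orbifolds is \emph{elliptic} if it equals $\ell\circ\Ell$ for some linear form $\ell$. No continuity is required of linear forms.

When $m$ is fixed and $a\in\Z/m$ is nonzero, we write $E_a$, $G_a$, $\wp_a$ and $F_a(z)$ for the values at $x=a/m$. We put $E_0=0$. The following facts can be found in \cite[\S3]{bg}. The $E_a=-E_{-a}$ are modular forms of weight one on $\Gamma_1(m)$, and the $\wp_a$ and $G_a$ are Eisenstein series of weight two. Up to a constant term and a nonzero factor independent of $a$, their expansions in $q=e^{2\pi i\tau}$ are
\begin{equation}\label{q}
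\begin{aligned}
E_a&:\ \sum_{d,d'\geq1}(\zeta^{ad}-\zeta^{-ad})\,q^{dd'},\\
\wp_a&:\ \sum_{d,d'\geq1}d\,(\zeta^{ad}+\zeta^{-ad}-2)\,q^{dd'},\\
G_a&:\ \sum_{d,d'\geq1}d'(\zeta^{ad}+\zeta^{-ad})\,q^{dd'},
\end{aligned}
\end{equation}
where $\zeta=e^{2\pi i/m}$. In particular the $E_a$ with $0<a<m/2$ are linearly independent. Finally, if $a,b,c$ are nonzero and $a+b+c=0$, then
\begin{equation}\label{three}
(E_a+E_b+E_c)^2=\wp_a+\wp_b+\wp_c.
\end{equation}

\subsection{Modular Symbols}

\begin{df}
We denote by $M_m$ the space of functions $B:(\Z/m)^2\to\C$ such that
$$B(a,b)=B(b,a)=-B(-a,b),$$
$$B(a,b)+B(b,c)+B(c,a)=0\quad\mbox{whenever }a+b+c=0.$$
For a type $a$ we put $\psi_B(a)=\sum_{i<j}B(a_i,a_j)$.
\end{df}

Let $\Gamma=GL_2(\Z)\ltimes m\Z^2$. It acts on $\Z^2$ by affine maps, and on the set $\PP^1(\Q)$ of directions through its linear part. Let $\eps:\Gamma\to\{\pm1\}$ be the determinant. An element $B\in M_m$ is the same thing as a family of functions $\Phi_v:\PP^1(\Q)^2\to\C$, indexed by $v\in\Z^2$, such that
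$$\Phi_v(x,y)+\Phi_v(y,z)=\Phi_v(x,z),\qquad \Phi_{\gamma v}(\gamma x,\gamma y)=\eps(\gamma)\Phi_v(x,y).$$
The correspondence is $\Phi_{ae_1+be_2}(e_1,e_2)=\det(e_1,e_2)B(a,b)$, for every basis $(e_1,e_2)$ of $\Z^2$. Indeed, the conditions on $B$ give the relations in Manin's presentation of the divisors of degree zero on $\PP^1(\Q)$ \cite{ma}. Note that $\Phi_v=0$ for $v\in m\Z^2$.

\section{Stringy Invariants Attached to Modular Symbols}

In this section we fix $n\geq3$, $m\geq2$ and $B\in M_m$.

\subsection{A Dehn Invariant}

Let $C\subset\R^2$ be a convex rational cone of dimension two. If $C$ is strictly convex, with boundary directions $x,y$ in counterclockwise order, put $\Phi_v(C)=\Phi_v(x,y)$. If $C$ is a half-plane or the plane, put $\Phi_v(C)=0$. By the cocycle relation, $\Phi_v(C)$ is additive under subdivision. Moreover $\Phi_{\gamma v}(\gamma C)=\Phi_v(C)$ for all $\gamma\in\Gamma$.

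Let $P\subset\R^{n-1}$ be a rational polytope of full dimension, and let $T_xP$ be its tangent cone at $x$. For each affine subspace $L$ of codimension two spanned by lattice points, choose a linear surjection $\pi:\Z^{n-1}\to\Z^2$ which contracts $L$ to a point. Give $L$ the measure for which a unimodular simplex has volume one. We set
$$d_B(P)=\sum_L\int_{L\cap P}\Phi_{\pi(L)}\big(\pi(T_xP)\big)\,dx.$$
Only the subspaces spanned by faces of $P$ contribute. The number $d_B(P)$ does not depend on the choices of $\pi$, and it is invariant under $GL_{n-1}(\Z)\ltimes m\Z^{n-1}$.

Now let $N$ be a lattice of rank $n$ and $\sigma\subset N_\R$ a rational cone of full dimension. Let $A:N\to\Q$ be a linear form which is positive on $\sigma-\{0\}$. If $A(N)\neq\frac1m\Z$, put $d_B(\sigma,A)=0$. Otherwise choose $n_0\in N$ with $A(n_0)=1/m$, and take $mn_0$ as the origin of the affine lattice $N\cap\{A=1\}$. This identifies that lattice with $\Z^{n-1}$, up to $GL_{n-1}(\Z)\ltimes m\Z^{n-1}$. Put
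$$d_B(\sigma,A)=d_B(\sigma\cap\{A=1\}).$$

\begin{lem}\label{add}
The functions $d_B(P)$ and $d_B(\sigma,A)$ are additive under rational polyhedral subdivisions.
\end{lem}

\begin{pf}
Let $P=\bigcup P_i$ be a subdivision, and fix $L$. For almost every $x\in L\cap P$, every facet hyperplane of the $P_i$ which passes through $x$ contains $L$. For such $x$, the cones $\pi(T_xP_i)$ with $x\in P_i$ subdivide $\pi(T_xP)$. We apply $\Phi_{\pi(L)}$ and integrate.
\end{pf}

\subsection{Invariance Theorem}

Let $(X,\Delta)$ be a klt pair of dimension $n$, and let $f:Z\to X$ be a log resolution. For $z\in Z$, list the numbers $A_j$ of the components of $\Delta_Z$ through $z$, and complete the list to length $n$ with entries $1$. This gives a linear form $A_z$ on $\Z^n$. Put
$$s(z)=d_B(\R_{\geq0}^n,A_z),\qquad
\delta_B(x)=\int_{f^{-1}(x)}s\,d\chi,\qquad
D_B(X,\Delta)=\int_Z s\,d\chi=\int_X\delta_B\,d\chi.$$
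These are integrals of constructible functions against the Euler characteristic.

\begin{thm}\label{tD}
\begin{enumerate}
\item The function $\delta_B$ does not depend on the resolution. Hence $D_B$ is invariant under $K$-equivalence.
\item On orbifolds, $D_B$ is a Chern number.
\item If $\X$ is cyclotomic, and $a(x)$ denotes the type at $x$, then
$$D_B(\X)=\int_{\{x\in X\,:\,G_x=\mu_m\}}\psi_B(a(x))\,d\chi.$$
This is the sum of $m\int_{\X_m}\psi_B(a)\,c_{top}(\X_m)$ and of terms of level greater than $m$.
\end{enumerate}
\end{thm}

\begin{pf}
$(1)$ First let $Z'\to Z$ be the blow-up of a smooth centre of codimension $r$ which has normal crossings with $\Delta_Z$. Near a point $z$ of the centre, choose coordinates in which the centre and the components of $\Delta_Z$ are coordinate subspaces. The fibre over $z$ is $\PP^{r-1}$, and on it the function $s'$ of $Z'$ is constant on torus orbits. The integral of $s'$ over the fibre is therefore the sum of its values at the $r$ fixed points. These values are the numbers $d_B(\sigma_i,A_z)$, where the $\sigma_i$ are the cones of the corresponding star subdivision of $\R^n_{\geq0}$. Their sum is $s(z)$ by \ref{add}. So such a blow-up does not change $\delta_B$.

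Now take two log resolutions. Choose a smooth dense open set $U\subset X$, disjoint from $\Delta$, over which both are isomorphisms. After blow-ups of the above kind, the complement of $U$ is a simple normal crossings divisor in each of them. By weak factorization \cite[0.3.1 and the remarks following it]{akmw}, they are then joined over $X$ by a chain of such blow-ups and their inverses. This proves $(1)$.

$(2)$ Log resolutions pull back along \'etale maps. So by $(1)$, $\delta_B(x)$ depends only on the pair $(G_x,T_x)$. The Gauss--Bonnet formula for stacks (see \cite{toe}) gives
$$\int_{\X^{G,V}}c_{top}=\int_X\frac{\#\{G\hookrightarrow G_x\ :\ T_x\simeq V\}}{|G_x|}\,d\chi.$$
As functions of $(G_x,T_x)$, the integrands on the right form a triangular system with nonzero diagonal. Every function of $(G_x,T_x)$ is thus a locally finite linear combination of them.

$(3)$ Let $G_x=\mu_h$, and lift its characters to integers $a_i$ with sum $1$. \'Etale locally, $(X,\Delta)$ is the toric pair given by
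$$N=\Z^n+\Z\,\frac ah,\qquad\sigma=\R^n_{\geq0},\qquad A=\mbox{sum of the coordinates}.$$
Using a toric resolution and \ref{add}, we get $\delta_B(x)=d_B(\sigma,A)$. Since $A(N)=\frac1h\Z$, this vanishes unless $h=m$.

If $h=m$, then $N\cap\{A=1\}=\Z^n\cap\{A=1\}$, the origin is $a$, and $P$ is the standard simplex. Its face $x_i=x_j=0$ has volume one. The map $\pi=(x_i-a_i,x_j-a_j)$ sends this face to $(-a_i,-a_j)$, and its tangent cone to the positive quadrant. So the face contributes $B(a_i,a_j)$, which gives the formula. The last assertion follows from Gauss--Bonnet and M\"obius inversion over the $\X_{md}$.
\end{pf}

\section{The Classification Theorem}

Except in \ref{cor}, all orbifolds now have dimension three.

\subsection{The Elliptic Genus of Cyclotomic Orbifolds}

\begin{lem}\label{red}
Every orbifold $\X$ is $K$-equivalent to a cyclotomic orbifold $\X'$, whose stabilizers over $x$ are subgroups of $\det(G_x)$. The construction is canonical and local on $X$, and it changes nothing where $\X$ is already cyclotomic.
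\end{lem}

\begin{pf}
Let $\pi:\X\to\X_0$ be the relative moduli space of $\det T:\X\to B\mathbf G_m$ \cite[3.1]{aov}. \'Etale locally on $X$ we have $\X=[U/G_x]$ and $\X_0=[(U/H)/(G_x/H)]$, where $H=G_x\cap SL(T_x)$.

Choose $r$ such that $\mathcal E=\bigoplus_{i\leq r}T^{\otimes i}$ contains every irreducible representation of every stabilizer. Let $\X'\to\X_0$ be the blow-up of the coherent sheaf $\pi_*\mathcal E$. This is the universal birational morphism on which the sheaf becomes locally free modulo torsion, and it is projective.

Locally on $U/H$, both $\pi_*\mathcal E$ and the direct image of $\mathcal O_U$ are sums of all the modules of covariants, with positive multiplicities. They therefore have the same blow-up, namely the main component $Y$ of the $H$-Hilbert scheme of $U$. By \cite[1.2]{bkr}, $Y\to U/H$ is a crepant resolution. So $\X'$ is locally $[Y/(G_x/H)]$. It is smooth, and its stabilizers act faithfully on its canonical bundle.
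\end{pf}

We write $c=c_1(\X)$.

\begin{prop}\label{formula}
If $\X$ is cyclotomic, then $\Ell(\X)=\sum\Ell_{\alpha,\beta}(\X)$, the sum being over $(\alpha,\beta)\in(\Q/\Z)^2$. For $(\alpha,\beta)$ of order $m$, the summand is
$$\Ell_{\alpha,\beta}(\X)=\int_{\X_m}e^{kc}\prod_{a_i=0}x_iF(x_i,z)\prod_{a_i\neq0}F_{a_i\alpha,a_i\beta}(x_i,z),$$
where $x_i$ is the Chern root of $T_\X$ of character $a_i$. Each $\Ell_{\alpha,\beta}(\X)$ is a linear function of $\Ell(\X)$.
\end{prop}

\begin{pf}
We use the McKay correspondence of Borisov and Libgober \cite[5.3]{bl2}. Let a finite group $H$ act faithfully on a smooth projective variety $Y$. Let $\sum(1-A_j)D_j$ be a simple normal crossings divisor with invariant components and $A_j>0$. Their theorem says that the genus of the quotient pair is the average over $H$,
$$\frac1{|H|}\sum_{gg'=g'g}\int_{Y^{g,g'}},$$
of the following product. It has the exponential factor, a factor $xF(x,z)$ for each tangent root, a factor $F_{\alpha,\beta}(x,z)$ for each normal root, and a factor $F_{\alpha,\beta}(D_j,A_jz)/F_{\alpha,\beta}(D_j,z)$ for each $j$. In each factor, $e^{2\pi i\alpha}$ and $e^{-2\pi i\beta}$ are the eigenvalues of $g$ and $g'$ on the corresponding line.

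Let $h$ be the index of $\X$. Twist $\det T$ by a line bundle from $X$ to get $L$ such that $L^h$ is very ample on $X$. Take general divisors $D_1,\dots,D_4\in|L^h|$. Let $Y\subset L^{\oplus4}$ be obtained by extracting $h$-th roots of their equations. The $D_j$ have no common point and the stabilizers act faithfully on $L$, so $Y$ is a smooth projective variety.

The quotient $[Y/\mu_h^4]$ is the root stack of $\X$ along the $D_j$. Its stabilizers are the products of $G_x$ with one copy of $\mu_h$ for each $D_j$ through $x$. Apply the theorem with $A_j=h$ along the ramification divisors, so that the quotient pair is $(X,\Delta)$. Sum first over the pairs of elements in the copies of $\mu_h$. We obtain the stated formula, with the integrand multiplied by
$$\prod_{j=1}^4\ \frac1{hF(D_j,z)}\sum_{h\alpha=h\beta=0}F_{\alpha,\beta}(D_j/h,hz).$$
This product is $1$. Indeed, as functions of $x$, both $F(x,z)$ and $\frac1h\sum F_{\alpha,\beta}(x/h,hz)$ have multipliers $1$ and $e^{-2\pi iz}$ under $1$ and $\tau$. Both have only simple poles, on the lattice, with residue $1$ at $0$. So they are equal.

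Since $\sum a_i=1$, (\ref{per}) shows that $\Ell_{\alpha,\beta}$ is an eigenvector for the substitutions $z\mapsto z+1$ and $(z,k)\mapsto(z+\tau,k+2\pi i)$. The eigenvalues are $e^{2\pi i\beta}$ and $e^{-2\pi i\alpha}$. This gives the last assertion.
\end{pf}

Let $m\geq2$. Call a number of level $m$ \emph{canonical} if its integrand is divisible by $c$. Modulo multiples of $c$, the integrand of a number $m\int_{\X_m}P$ has a unique normal form:
\begin{equation}\label{normal}
\begin{array}{lll}
\mbox{points} & a=(a_1,a_2,a_3): & \psi(a),\\
\mbox{curves} & a=(0,u,1-u): & \psi(a)\,c_1+\lambda(u)(x_u-x_{1-u}),\\
\mbox{surfaces} & a=(0,0,1): & \psi(a)\,c_2+\kappa\, e^2.
\end{array}
\end{equation}
Here $c_1,c_2$ are the Chern classes of the component, and $x_u$, $x_{1-u}$, $e$ are the normal Chern roots. The coefficients satisfy $\lambda(1-u)=-\lambda(u)$. We call the function $\psi$ on types the \emph{Euler coefficient} of the number.

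Define a function $\Psi$ on types, with values in modular forms of weight two, by
$$2\Psi(a)=(E_{a_1}+E_{a_2}+E_{a_3})^2-
\begin{cases}\wp_{a_1}+\wp_{a_2}+\wp_{a_3}&\mbox{for points,}\\ 0&\mbox{for curves,}\\ \wp_1&\mbox{for surfaces.}\end{cases}$$

\begin{prop}\label{ell}
On cyclotomic orbifolds the following hold.
\begin{enumerate}
\item The numbers of level $1$ are elliptic, and so are the canonical numbers of level $m\geq2$.
\item Let $C$ be a constant, $g$ an odd function on $\Z/m$, and $\ell$ a linear form. There is an elliptic number of level $m$ with Euler coefficient
$$C+g(a_1)+g(a_2)+g(a_3)+\ell(\Psi(a)).$$
\item Conversely, expand an elliptic number by \ref{formula}. The Euler coefficient of its term of level $m$ has the form in $(2)$.
\end{enumerate}
\end{prop}

\begin{pf}
We have $xF(x,z)=1+xE(z)+x^2G(z)+\cdots$. In $\Ell_{0,0}$, the coefficients of $k^3$, $kz^{-2}$ and $z^{-3}$ give the integrals of $c^3$, $c\,c_2(\X)$ and $c_3(\X)$. This settles level $1$.

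Let $m\geq2$, and let a prime denote $\partial/\partial x$. Apart from the factor $e^{kc}$, the integrand of $\Ell_{1/m,0}$ is $F_{a_1}F_{a_2}F_{a_3}$ on a point. On a curve of type $(0,u,v)$ it is
$$F_uF_v+\big(c_1E(z)F_uF_v+x_uF'_uF_v+x_vF_uF'_v\big).$$
On a surface it is
$$F_1+\big(c_1E(z)F_1+eF_1'\big)+\big((c_2\wp(z)+c_1^2G(z))F_1+c_1eE(z)F_1'+\tfrac12e^2F_1''\big).$$
Recall that $F_u=z^{-1}+E_u+zG_u+O(z^2)$ and $F'_u=\eta-\wp_u+O(z)$.

$(1)$ The coefficient of $k^2$ gives the integral of $c^2$ over the surfaces. Let $r=\lfloor(m+1)/2\rfloor$. The remaining canonical numbers are spanned by the integral $t_1$ of $c\,c_1$ over the surfaces, and the integrals $t_u$ of $c$ over the curves of type $(0,u,1-u)$, for $2\leq u\leq r$. The coefficients of $kz^{-2}$ and $kz^{-1}$ are
$$\sum_{u=1}^rt_u\qquad\mbox{and}\qquad\sum_{u=1}^rt_u(E_u-E_{u-1}).$$
The forms $E_1,\dots,E_{r-1}$ are independent. We have $E_r=0$ for $m$ even and $E_r=-E_{r-1}$ for $m$ odd. So the second sum gives $t_u-t_{u+1}$ for $u\leq r-2$, and, if $r\geq2$, either $t_{r-1}-t_r$ or $t_{r-1}-2t_r$. With the first sum these determine all the $t_u$.

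$(2)$ Put $k=0$. The coefficients of $z^{-3}$, $z^{-2}$ and $z^{-1}$ in $m\,\Ell_{1/m,0}$ have Euler coefficients $1$, $\sum E_{a_i}$ and $\Psi$. For points and surfaces this is read off from the formulas above. For curves, one subtracts from the coefficient of $c_1$ the mean of those of $x_u$ and $x_v$. In order $z^{-1}$ this gives
$$E_uE_v+G_u+G_v+\eta-\tfrac12(2\eta-\wp_u-\wp_v)=\tfrac12(E_u+E_v)^2.$$
By independence of the $E_u$, every odd function $g$ is obtained by applying a linear form to $u\mapsto E_u$.

$(3)$ Regard the integrals of monomials over the components of $\X_m$ as independent variables. The formulas deduced from (\ref{per}) and (\ref{mod}) are identities in these variables. Give the variables values for which the canonical numbers and the three polar coefficients in $(2)$ vanish.

Then $\Ell_{1/m,0}$ is independent of $k$ and entire in $z$. It has multipliers $1$ and $e^{-2\pi i/m}$, so it is zero. The group $SL_2(\Z)$ is transitive on the pairs $(\alpha,\beta)$ of order $m$. By (\ref{mod}), all the corresponding $\Ell_{\alpha,\beta}$ vanish as well. By linear algebra, a linear form in these $\Ell_{\alpha,\beta}$ is therefore a combination of canonical numbers and of linear forms in the three polar coefficients.
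\end{pf}

\subsection{The Flop Equation}

Let $m\geq2$. For $u,v\in\Z/m$, consider the equation
\begin{equation}\label{flop}
\begin{split}
\psi(u,v,1-u-v)&+\psi(1-u,1-v,u+v-1)\\
&=\psi(u,1-v,v-u)+\psi(1-u,v,u-v).
\end{split}
\end{equation}
It is preserved by $u\leftrightarrow v$ and by $u\leftrightarrow1-u$. Let $\mathcal S_m$ be the space of functions on types which satisfy it for all $u,v\notin\{0,1\}$. Let $\mathcal V_m$ be the subspace of those which satisfy it for all $u,v$. Put
$$t(v)=\psi(1,v,-v)-\psi(1,0,0).$$
For $u=0$, equation (\ref{flop}) reads $t(v)=t(v-1)$. So $\mathcal V_m$ is defined in $\mathcal S_m$ by $t=0$. Since $t$ is even and $t(0)=0$, its codimension is at most $\lfloor m/2\rfloor$.

\begin{lem}\label{fl}
Let $\phi=\sum_{m'\geq m}\phi_{m'}$ be an invariant Chern number of cyclotomic orbifolds. The Euler coefficient $\psi$ of $\phi_m$ lies in $\mathcal S_m$. If $\psi=0$, then $\phi_m$ is canonical.
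\end{lem}

\begin{pf}
By \ref{ell} $(1)$ we may assume that $\phi_m$ is in the normal form (\ref{normal}). Let $Y^+$ and $Y^-$ be the two small resolutions of the quadric cone $y_1y_2=y_3y_4$ in $\PP^4$. Let $\mu_m$ act on $(y_0,\dots,y_4)$ with characters $(0,u,1-u,v,1-v)$. Let a torus of rank three act with weights $(0,U,S-U,V,S-V)$. The torus has two fixed points on each exceptional curve. Their types and tangent weights are
$$\begin{array}{lll}
Y^+: & (u,v,1-u-v) & (U,V,S-U-V)\\
 & (1-u,1-v,u+v-1) & (S-U,S-V,U+V-S)\\
Y^-: & (u,1-v,v-u) & (U,S-V,V-U)\\
 & (1-u,v,u-v) & (S-U,V,U-V).
\end{array}$$
The orbifolds $[Y^\pm/\mu_m]$ are cyclotomic near these curves. Applying \ref{red}, we obtain $K$-equivalent cyclotomic orbifolds $\X^\pm$ of index dividing $m$, which agree away from the curves. Hence $\phi_m(\X^+)=\phi_m(\X^-)$.

We compute both sides by torus localization. All contributions cancel except those of the four points above. A point of type $a$ and weights $(x_1,x_2,x_3)$ contributes $\psi(a)$. It also contributes $\lambda(a_2)(x_2-x_3)/x_1$ if $a_1$ is the only zero character, and $\kappa x_3^2/x_1x_2$ if $a_1=a_2=0$.

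Suppose that $u,v\notin\{0,1\}$. Terms in $\lambda$ then occur only when an exceptional curve is fixed by $\mu_m$, and those of its two ends cancel. This gives (\ref{flop}).

Suppose that $u=0$ and $v\notin\{0,1\}$. The terms in $\lambda$ give
$$\lambda(v)\frac{2V+U-S}U-\lambda(v)\frac{2V-U-S}U=2\lambda(v).$$
So $2\lambda(v)=t(v)-t(v-1)$.

Suppose that $u=v=0$. The coefficient of $\kappa$ is
$$\frac{(S-U-V)^2}{UV}-\frac{(S-V)^2}{U(V-U)}-\frac{(S-U)^2}{V(U-V)}=1.$$
So $\kappa=-t(1)$. Thus $\psi$ determines $\lambda$ and $\kappa$.
\end{pf}

Let $\mathcal U_m$ be the space of the functions $C+\sum g(a_i)+\psi_B(a)$, with $C$ constant, $g$ odd and $B\in M_m$. We prove in the appendix (\ref{a1}) that it is a subspace of $\mathcal V_m$ of codimension at most $\lfloor m/2\rfloor+1-\sigma_0(m)$. Therefore
\begin{equation}\label{upper}
\dim\mathcal S_m/\mathcal U_m\leq2\lfloor m/2\rfloor+1-\sigma_0(m).
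\end{equation}
We now show that the elliptic genus fills this quotient. Let $W_m$ be the span of the $\wp_a$ and the $E_a^2$.

\begin{lem}\label{W}
We have $\dim W_m\geq2\lfloor m/2\rfloor+1-\sigma_0(m)$.
\end{lem}

\begin{pf}
Consider a linear relation among the $\wp_a$ and $G_a$, for $1\leq a\leq m/2$. By (\ref{q}), its coefficients are encoded by two functions $h,h'$ on $\Z/m$, with $h'$ of mean zero, such that
$$\sum_{dd'=N}\big(d\,h(d)+d'h'(d)\big)=0\qquad\mbox{for all }N\geq1.$$
So $h'$ determines $h$, and hence the relation.

Let $r$ be a unit of $\Z/m$. Replace $N$ by $Nl$, where $l$ is a prime with $l\equiv r$ which does not divide $N$. The left side becomes an affine function of $l$, and it vanishes for infinitely many $l$. Its constant term $\sum_{dd'=N}(d\,h(d)+d'h'(dr))$ is thus zero. Subtracting the original equation and using induction on $N$, we get $h'(dr)=h'(d)$ for all $d$. So $h'(d)$ depends only on $\gcd(d,m)$. The space of relations therefore has dimension at most $\sigma_0(m)-1$.
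\end{pf}

\begin{lem}\label{sum}
Suppose that $\ell\circ\Psi=C+\sum g(a_i)+\psi_B$, with $g$ odd and $B\in M_m$. Then $\ell$ vanishes on $W_m$, and $C=0$ and $g=0$.
\end{lem}

\begin{pf}
Put $\psi=\ell\circ\Psi$. It lies in $\mathcal V_m$, so $0=t(v)=-\ell(\wp_v)$ for $v\neq0$. Hence $2\psi(a)=\ell((\sum E_{a_i})^2)$ for every type. By (\ref{three}), $\ell((E_a+E_b+E_c)^2)=0$ whenever $a+b+c=0$. This is trivially true if one of the indices is zero.

Fix $a\in\Z/m$ and put $s=1-a$. We compute $\rho=\sum_u\psi(a,u,s-u)$ in two ways. Write $w(a)=\ell(E_a^2)$ and $y_u=E_u+E_{s-u}$. Since $\sum_uy_u=0$, we have
$$2\rho=m\,w(a)+\sum_u\ell(y_u^2),\qquad 0=\sum_u\ell\big((y_u-E_s)^2\big)=m\,w(s)+\sum_u\ell(y_u^2).$$
So $2\rho=m(w(a)-w(a-1))$.

On the other hand, $\psi_B$ contributes nothing to $\rho$. Indeed $B$ is odd in each variable, and $B(u,s-u)=B(u,s)+B(s-u,s)$. So $\rho=m(C+g(a))$.

We conclude that $w(a)-w(a-1)=2C+2g(a)$. Summing over $a$ gives $C=0$. Since $w$ is even and $g$ is odd, we then get $2w(a)=w(a-1)+w(a+1)$. So $w$ is constant, and equal to $w(0)=0$. Hence $g=0$.
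\end{pf}

\begin{prop}\label{span}
Every element of $\mathcal S_m$ has the form $C+\sum g(a_i)+\ell\circ\Psi+\psi_B$.
\end{prop}

\begin{pf}
By \ref{ell} $(2)$ and \ref{fl}, the functions $\ell\circ\Psi$ lie in $\mathcal S_m$. By \ref{sum}, their image in $\mathcal S_m/\mathcal U_m$ has dimension at least $\dim W_m$. We conclude by \ref{W} and (\ref{upper}).
\end{pf}

\subsection{Proof of the Theorem}

\begin{thm}\label{tA}
Every invariant Chern number of three-dimensional orbifolds has the form
$$\ell\circ\Ell+\sum_{m\geq2}D_{B_m},\qquad B_m\in M_m.$$
The same holds for the class of orbifolds of index dividing $h$, with $m$ dividing $h$.
\end{thm}

\begin{pf}
Both sides are invariant. By \ref{red}, it is enough to obtain the equality on cyclotomic orbifolds. We remove the terms $\phi_m$ one at a time. The term $\phi_1$ is elliptic by \ref{ell} $(1)$.

Suppose that the terms of level less than $m$ have been removed. The Euler coefficient of $\phi_m$ lies in $\mathcal S_m$ by \ref{fl}, so it has the form given in \ref{span}. By \ref{ell} $(2)$ and \ref{tD} $(3)$, we can cancel it by subtracting an elliptic number of level $m$ and some $D_{B_m}$. This creates no term of lower level. What remains in level $m$ is canonical by \ref{fl}, hence elliptic, and we subtract it too.

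The elliptic number subtracted at stage $m$ is a linear form in $\Ell_{1/m,0}$. Only finitely many stages affect a given orbifold, so these linear forms add up to one linear form $\ell$.

For the last assertion, note that \ref{red} preserves the class in question, and that stage $m$ uses only orbifolds of index dividing $m$.
\end{pf}

To compare the two kinds of invariants, we use the main theorem of Borisov and Gunnells \cite{bg}. For a prime $p\geq5$ it says the following. \emph{Modulo Eisenstein series, the products $E_aE_b$ span the same space as the newforms $f\in S_2(\Gamma_1(p))$ with $L(f,1)\neq0$.}

\begin{thm}\label{tB}
Let $p$ be a prime. Consider the invariant Chern numbers of three-dimensional orbifolds of index dividing $p$. The elliptic ones form a subspace of codimension
$$\#\{\mbox{normalized newforms }f\in S_2(\Gamma_1(p))\ :\ L(f,1)=0\}.$$
This codimension is zero if and only if $p\leq31$ or $p\in\{41,47,59,71\}$, that is, if and only if $p$ divides the order of the Monster.
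\end{thm}

\begin{pf}
By \ref{a2}, $\dim M_p$ is the genus of $X_1(p)$, which is the number of all newforms. If $p<5$ it is zero, and \ref{tA} concludes. Let $p\geq5$.

Let $\ell$ be a linear form vanishing on $W_p$. By (\ref{three}), the function $B_\ell(a,b)=\ell(E_aE_b)$ lies in $M_p$, and $\ell\circ\Psi=\psi_{B_\ell}$. The Eisenstein space of weight two on $\Gamma_1(p)$ has dimension $p-2$, so it equals $W_p$ by \ref{W}. By Borisov--Gunnells, the $B_\ell$ thus form a subspace whose dimension is the number of newforms with $L(f,1)\neq0$. In view of \ref{tA}, the formula for the codimension follows from the next two steps.

\step{a} \emph{The number $D_{B_\ell}$ is elliptic.}

On cyclotomic orbifolds of index dividing $p$, it has level $p$ and Euler coefficient $\ell\circ\Psi$. We apply \ref{ell} and \ref{fl}, and then \ref{red}.

\step{b} \emph{If $D_B$ is elliptic, then $B$ is one of the $B_\ell$.}

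We first check that the Euler coefficient of a number $\phi_1+\phi_p$ is determined by its values. Suppose that the number vanishes on the following orbifolds.
\begin{itemize}
\item Smooth threefolds. They show that $\phi_1=0$.
\item Quotients $[Y/\mu_p]$, where $Y$ is the cyclic cover of a smooth threefold $Z$ branched along a smooth member of $|L^p|$, with $L$ very ample. The numbers $e^2$, $c_1e$, $c_1^2$, $c_2$ of the fixed surface are related to $L^3$, $L^2c_1(Z)$, $Lc_1(Z)^2$, $Lc_2(Z)$ by an invertible triangular system. The latter are linearly independent functions of $(Z,L)$. So $\psi(0,0,1)=0$.
\item Quotients $[Y/\mu_p]$, where $Y\subset\PP(V\oplus\C^{7-r})$ is cut out by three general invariant forms of degree $jp$. Here $V$ has dimension $r\in\{2,3\}$, and its characters are nonzero with sum $1$. The threefold $Y$ is smooth and misses $\PP(V)$. Its fixed locus is a complete intersection in $\PP^{6-r}$ with normal bundle $V\otimes\mathcal O(1)$. For $r=3$ we get $\psi=0$ on the types of points. For $r=2$ the term in $\lambda$ vanishes, and the degrees of $c_1$ and $c$ are in the ratio $(5-3jp):(7-3jp)$. Two values of $j$ then give $\psi=0$ on the types of curves.
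\end{itemize}
Now suppose that $D_B$ agrees with an elliptic number on these orbifolds. By \ref{ell} $(3)$, we have $\psi_B=C+\sum g(a_i)+\ell\circ\Psi$. By \ref{sum}, $\ell$ vanishes on $W_p$ and $\psi_B=\psi_{B_\ell}$. By \ref{a2}, $B=B_\ell$.

\medskip
It remains to list the primes. The quotient of $X_0(p)$ by the Fricke involution has genus zero exactly for the fifteen primes of the statement. Ogg observed that these are the prime divisors of the order of the Monster \cite{og}. For any other prime there is a newform fixed by this involution. Its functional equation has sign $-1$, so $L(f,1)=0$. For the fifteen primes, all newforms on $\Gamma_1(p)$ have $L(f,1)\neq0$. This is a modular symbol computation of Conrad, Edixhoven and Stein \cite[6.2.1 and its proof]{ces}.
\end{pf}

\subsection{Examples}

We first draw the consequences in higher dimension and for group actions. The character-valued elliptic genus of a $\mu_p$-variety assigns to each $g\in\mu_p$ the Lefschetz form of the elliptic genus, an integral over the fixed locus of $g$.

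\begin{cor}\label{cor}
Let $n\geq3$, and let $p$ be a prime which does not divide the order of the Monster.
\begin{enumerate}
\item Some invariant Chern number of $n$-dimensional orbifolds is not elliptic, even on the orbifolds whose stabilizers have order $1$ or $p$.
\item There is a characteristic number of the fixed locus of smooth projective $\mu_p$-varieties of dimension $n$, not assumed connected, with the following two properties. It is invariant under all equivariant $K$-equivalences, in particular under equivariant flops. It is not a linear function of the character-valued elliptic genus.
\end{enumerate}
\end{cor}

Thus the question of \cite{wae} has a negative answer for these finite groups.

\medskip
\begin{pf}
Choose $B\in M_p$ which is not one of the $B_\ell$. By Step $(b)$, there is a linear combination $\xi$ of the orbifolds listed there with $\Ell(\xi)=0$ and $D_B(\xi)\neq0$. Multiply it by $(\PP^1)^{n-3}$. The genus remains zero, and by \ref{tD} $(3)$ the number $D_B$ is multiplied by $2^{n-3}$. This proves $(1)$.

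For $(2)$, take $Y\mapsto D_B([Y/\mu_p])$, with value zero on components where the action is trivial. Each orbifold in $\xi$ is a quotient $[Y/\mu_p]$, where a variety $Z$ is the quotient of $\mu_p\times Z$. In each case $\mu_p$ acts on $\det T$ by the identity character along the fixed locus. So the character-valued genus at $e^{2\pi i\alpha}$ is $p\,\Ell_{\alpha,0}$. It vanishes on $\xi$ by \ref{formula}, and hence on the product with $(\PP^1)^{n-3}$.
\end{pf}

We end with the first case, $p=37$. Let $\beta$ be the odd function on $\Z/37$ given for $0\leq x\leq18$ by
$$\beta(x)=\begin{cases}1&x=3,4,17,\\-1&x=8,9,12,13,14,\\0&\mbox{otherwise.}\end{cases}$$
One checks that $\beta(1/x)=\beta(x)$ and $\beta(x)=\beta(1+x)+\beta(1+1/x)$ for $x\neq0$. So $B(a,b)=\beta(a/b)$, extended by zero, lies in $M_{37}$. Let $\X$ be a threefold whose only stacky points are isolated points $\frac1{37}(a,b,c)$. Then the integer
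$$D_B(\X)=\sum_{\mbox{\scriptsize points with }a+b+c\neq0}\big(\beta(a/b)+\beta(b/c)+\beta(c/a)\big)$$
depends only on the $K$-equivalence class of $\X$.

The invariant $D_B$ is not elliptic. To see this, consider the forms $f_x=\pi^{-2}\sum_uE_{xu}E_u$ on $\Gamma_0(37)$. From $E_a=\pi\cot(\pi a/37)+4\pi\sin(2\pi a/37)\,q+\cdots$ we find
$$f_1=420+280\,q+\cdots,\qquad f_3=108+72\,q+\cdots.$$
The form $f_1$ spans the Eisenstein space of $\Gamma_0(37)$, so $35f_3-9f_1$ is a cusp form. By Borisov--Gunnells it is a multiple of the only newform on $\Gamma_0(37)$ with $L(f,1)\neq0$. Its coefficient of $q$ vanishes, so it is zero. Hence $\sum_uB_\ell(3u,u)=0$ for every $\ell$ vanishing on $W_{37}$, whereas $\sum_uB(3u,u)=36$. The newform which the elliptic genus misses here is that of the rank one curve $y^2+y=x^3-x$.

\section{Appendix}

We prove here the two combinatorial statements used in Section 4. We keep the notation $\Gamma$, $\eps$ and $\Phi_v$ of Section 2. We write $\Gamma_v$ for the stabilizer of $v\in\Z^2$, and $\Gamma_v^+$ for the kernel of $\eps$ in $\Gamma_v$.

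The barycentric coordinates of $0$ with respect to a unimodular triangle are three integers with sum $1$. Modulo $m$ they form a type, which is invariant under $\Gamma$. So a function $\psi$ on types is a $\Gamma$-invariant function on unimodular triangles. Equation (\ref{flop}) says that $\psi$ has the same sum on the two triangulations of a unimodular parallelogram. Here $(u,v)$ are the coordinates of $0$ in the affine frame of the parallelogram.

\begin{prop}\label{a1}
The space $\mathcal U_m$ is contained in $\mathcal V_m$, with codimension at most $\lfloor m/2\rfloor+1-\sigma_0(m)$.
\end{prop}

\begin{pf}
The constants and the functions $\sum g(a_i)$ satisfy (\ref{flop}) by inspection. The function $\psi_B$ is the restriction of $d_B$ to unimodular triangles, so it satisfies (\ref{flop}) by \ref{add}. Now let $\psi\in\mathcal V_m$.

\step{a} \emph{A cocycle on the lattice.}

Any two unimodular triangulations of a convex lattice polygon are joined by flips \cite{la}. So $\psi$ extends to an additive function of convex lattice polygons. Let $\nu(v_0,v_1,v_2)$ be its value on a triangle, multiplied by the sign of the orientation. Put $\nu=0$ on collinear triples. Then $\nu$ is alternating, and $\gamma\in\Gamma$ multiplies it by $\eps(\gamma)$. Subdividing the convex hull of four points gives
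\begin{equation}\label{coc}
\nu(v_1,v_2,v_3)-\nu(v_0,v_2,v_3)+\nu(v_0,v_1,v_3)-\nu(v_0,v_1,v_2)=0.
\end{equation}
The group $\Gamma$ is transitive on the unimodular triangles of the lattice $m\Z^2$. After subtracting a constant from $\psi$, we may therefore assume that $\nu$ vanishes on triples of points of $m\Z^2$.

For $\gamma\in\Gamma_v$ put $c_v(\gamma)=\nu(v,0,\gamma0)$. By (\ref{coc}),
$$c_v(\gamma\gamma')=c_v(\gamma)+\eps(\gamma)c_v(\gamma').$$
For $\gamma\in\Gamma_v^+$, (\ref{coc}) also shows that $c_v(\gamma)=\nu(v,o,\gamma o)$ for every $o\in m\Z^2$. Hence, for such $\gamma$ and all $\delta\in\Gamma$,
\begin{equation}\label{conj}
c_{\delta v}(\delta\gamma\delta^{-1})=\eps(\delta)c_v(\gamma).
\end{equation}

\step{b} \emph{Residues.}

Let $L$ be a lattice line through $v$, with primitive direction $e$. The transvection $\gamma_L(x)=x+m\det(e,x-v)\,e$ lies in $\Gamma$ and fixes $L$ pointwise. Apply (\ref{coc}) to $(v,w,0,\gamma_L0)$ with $w\in L$. It shows that $r(L)=c_v(\gamma_L)$ does not depend on $v\in L$.

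We have $\delta\gamma_L\delta^{-1}=\gamma_{\delta L}^{\eps(\delta)}$, so $r$ is $\Gamma$-invariant by (\ref{conj}). It is therefore an even function of $\det(e,v)\in\Z/m$.

The group $\Gamma_v^+$ contains the principal congruence subgroup $\Gamma(m)$, acting with centre $v$. The $\gamma_L$, for $L$ through $v$, are the loops around the cusps of $\Gamma(m)$. These cusps are indexed by the primitive vectors of $(\Z/m)^2$ up to sign, and the sum of their loops is zero in rational homology. Thus, for every $v$,
$$\sum_{e\ \mathrm{primitive}}r(\det(e,v))=0.$$
Apply this to $dv$ for each divisor $d$ of $m$. We find that the sum over all $e\in(\Z/m)^2$ vanishes too. So $r$ has sum zero on every subgroup of $\Z/m$. These are $\sigma_0(m)$ independent conditions on the space of even functions, which has dimension $\lfloor m/2\rfloor+1$.

It remains to prove that $r=0$ implies $\psi\in\mathcal U_m$.

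\step{c} \emph{Subtracting a modular symbol.}

Assume that $r=0$. The stabilizer in $\Gamma_v$ of a direction contains the corresponding group $\gamma_L^{\Z}$ with finite index. So the cocycle $c_v$ is a coboundary on this stabilizer. Orbit by orbit, we can therefore find $b:\PP^1(\Q)\to\C$ with
$$b(\gamma x)=\eps(\gamma)b(x)+c_v(\gamma)\qquad(\gamma\in\Gamma_v).$$
Put $\Phi_v(x,y)=b(y)-b(x)$. We do this for one $v$ in each $\Gamma$-orbit and extend by equivariance. This defines an element $B\in M_m$.

Points of $m\Z^2$ contribute nothing to $d_B$. So the cocycle attached to $\psi_B$ at $v\notin m\Z^2$ is $\gamma\mapsto\Phi_v(x,\gamma x)$, where $x$ is the direction of $v$. On $\Gamma_v^+$ this equals $c_v$. For $v\in m\Z^2$ both cocycles vanish. After subtracting $\psi_B$, we may thus assume that every $c_v$ vanishes on $\Gamma_v^+$. It is then a coboundary on $\Gamma_v$.

\step{d} \emph{Reduction to edges.}

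Since the $c_v$ are coboundaries, we can solve the equations
$$h(\gamma v)=\eps(\gamma)h(v)+\nu(\gamma v,0,\gamma0)\qquad(\gamma\in\Gamma,\ v\in\Z^2)$$
orbit by orbit. Put $T(v,w)=\nu(0,v,w)+h(v)-h(w)$. By (\ref{coc}),
$$T(\gamma v,\gamma w)=\eps(\gamma)T(v,w),\qquad\nu(v_0,v_1,v_2)=T(v_0,v_1)+T(v_1,v_2)+T(v_2,v_0).$$
Along a lattice line of primitive direction $e$, the function $T(v,v+e)$ has period $m$. So it can be written uniquely as
$$T(v,v+e)=g+b(v+e,e)-b(v,e),$$
where $g$ is constant on the line and $b(\cdot,e)$ is periodic with mean zero.

By uniqueness, $b(v,e)$ depends only on $v$ and the direction of $e$, and $\gamma\in\Gamma$ multiplies it by $\eps(\gamma)$. Likewise $g$ is an odd function of $\det(v,e)\in\Z/m$. For an edge of a positively oriented unimodular triangle, $\det(v,e)$ is the barycentric coordinate $a_i$ at the opposite vertex. Summing over the three edges gives
$$\psi=\sum g(a_i)+\psi_{B'},$$
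where $B'$ corresponds to $\Phi'_v(x,y)=b(v,y)-b(v,x)$. So $\psi\in\mathcal U_m$.
\end{pf}

\begin{prop}\label{a2}
If $p$ is prime, then $B\mapsto\psi_B$ is injective on $M_p$, and $\dim M_p$ is the genus of $X_1(p)$.
\end{prop}

The dimension is classical \cite{ma,kpt}, but the argument gives both statements.

\medskip
\begin{pf}
The points outside $p\Z^2$ form one $\Gamma$-orbit. So $B$ is determined by $\Phi_v$, where $v=(1,0)$. We have $\Gamma_v^+\simeq\Gamma_1(p)$, and $\Gamma_v$ is generated by this subgroup and the reflection $\iota=\mathrm{diag}(1,-1)$.

Let $x_0$ be the direction of $v$. The function $\psi_B$ determines the homomorphism $c_v(\gamma)=\Phi_v(x_0,\gamma x_0)$ on $\Gamma_v^+$. This homomorphism vanishes on parabolic elements, and conjugation by $\iota$ changes its sign. So it lies in the $(-1)$-eigenspace of $\iota$ on $H^1(X_1(p),\C)$. Since $\iota$ acts antiholomorphically, the dimension of this eigenspace is the genus. Every element of the eigenspace is obtained in this way: extend it to a cocycle on $\Gamma_v$ vanishing at $\iota$, and apply Step $(c)$.

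It remains to show that $c_v=0$ implies $B=0$. In that case $b(x)=\Phi_v(x_0,x)$ satisfies $b(\gamma x)=\eps(\gamma)b(x)$ for all $\gamma\in\Gamma_v$. Let $e$ be a primitive vector. Since $p$ is prime, we can complete $e$ to a basis $(e,e')$ such that $v$ is a multiple of $e$ or of $e'$ modulo $p$. One of the two coordinate reflections of this basis fixes $v$ modulo $p$. It gives an element of $\Gamma_v$ with $\eps=-1$ which fixes the direction of $e$. Hence $b=0$, and so $B=0$.
\end{pf}

\begin{thebibliography}{99}

\bibitem{akmw} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\bibitem{aov} D. Abramovich, M. Olsson, A. Vistoli, \emph{Twisted stable maps to tame Artin stacks}, J. Algebraic Geom. 20 (2011), 399--477.

\bibitem{ba} V. Batyrev, \emph{Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs}, J. Eur. Math. Soc. 1 (1999), 5--33.

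\bibitem{bg} L. Borisov, P. Gunnells, \emph{Toric modular forms and nonvanishing of $L$-functions}, J. reine angew. Math. 539 (2001), 149--165.

\bibitem{bl1} L. Borisov, A. Libgober, \emph{Elliptic genera of singular varieties}, Duke Math. J. 116 (2003), 319--351.

\bibitem{bl2} L. Borisov, A. Libgober, \emph{McKay correspondence for elliptic genera}, Ann. of Math. 161 (2005), 1521--1569.

\bibitem{bkr} T. Bridgeland, A. King, M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem{ces} B. Conrad, B. Edixhoven, W. Stein, \emph{$J_1(p)$ has connected fibers}, Doc. Math. 8 (2003), 331--408.

\bibitem{ka} T. Kawasaki, \emph{The Riemann--Roch theorem for complex $V$-manifolds}, Osaka J. Math. 16 (1979), 151--159.

\bibitem{kpt} M. Kontsevich, V. Pestun, Yu. Tschinkel, \emph{Equivariant birational geometry and modular symbols}, J. Eur. Math. Soc. 25 (2023), 153--202.

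\bibitem{kt} A. Kresch, Yu. Tschinkel, \emph{Birational types of algebraic orbifolds}, arXiv:1910.07922.

\bibitem{la} C. Lawson, \emph{Transforming triangulations}, Discrete Math. 3 (1972), 365--372.

\bibitem{ma} Yu. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972), 19--66.

\bibitem{og} A. Ogg, \emph{Automorphismes de courbes modulaires}, S\'eminaire Delange--Pisot--Poitou 16 (1974/75), expos\'e 7.

\bibitem{toe} B. To\"en, \emph{Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford}, $K$-Theory 18 (1999), 33--76.

\bibitem{tot} B. Totaro, \emph{Chern numbers for singular varieties and elliptic homology}, Ann. of Math. 151 (2000), 757--791.

\bibitem{wae} R. Waelder, \emph{Rigidity of differential operators and Chern numbers of singular varieties}, arXiv:0902.4518.

\bibitem{wan} C.-L. Wang, \emph{$K$-equivalence in birational geometry and characterizations of complex elliptic genera}, J. Algebraic Geom. 12 (2003), 285--306.

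\bibitem{za} D. Zagier, \emph{Periods of modular forms and Jacobi theta functions}, Invent. Math. 104 (1991), 449--465.

\end{thebibliography}

\end{document}
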